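# Minimax designs for two-phase case-control studies: what individual matching achieves and risk matching cannot

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a two-phase case-control study, a costly biomarker is measured on $n$ members of a cohort of size $N$ whose outcomes and covariates are known. Controls can be matched to cases individually, matched on a scalar risk score, or drawn with optimized probabilities. Existing theory compares such designs through variance constants. We show that they differ in rate of convergence once the covariate effect is left nonparametric. For logistic regression with Hölder-smooth nuisance functions, we determine the minimax risk for the adjusted log odds ratio over all estimators and all designs, including sequential ones. The bounds match up to constants at every sample size, prevalence and reference covariate distribution. One individually matched design attains them at all smoothness levels. With $d$ continuous covariates, smoothness $s$ and about $N_1$ cases, the rate is $(n\wedge N_1)^{-1/2}+M^{-2s/(4s+d)}$. Here $M=N_1N$ for individual matching, $M=nN_1$ for the best probability sample, and $M=n(n\wedge N_1)$ for risk matching. Matching can therefore recover the accuracy of the full cohort from a vanishing fraction of it, in settings where probability sampling needs a fixed fraction. Risk matching supports root-$n$ testing in a large enough cohort, but it supports root-$n$ estimation only if $s\ge d/4$, even when the risk is known.

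## 1. Introduction

Many cohorts record disease status and routine covariates for everyone but can afford to assay a new biomarker in only a few. The investigator must then decide whom to assay (White, 1982; Breslow and Cain, 1988). The classical answer is to match each case to a control with nearly the same covariates (Mantel and Haenszel, 1959; Breslow and Day, 1980). Its value has long been disputed (Kupper et al., 1981; Rose and van der Laan, 2009), and current advice is to restrict matching to a few strong confounders (Mansournia, Jewell and Greenland, 2018).

Close matches are scarce when there are many continuous covariates. One remedy, which goes back to Miettinen (1976), is to replace the covariates by a scalar score. Zhang, Mao and Wang (2026) develop this idea into the risk-matched case-control (RMCC) design, which samples within strata of a risk score fitted in Phase I. They report efficiency gains under a parametric logistic model, and they note that the coarseness of matching is seldom tied to an inferential criterion. This raises two questions. What is lost by matching on a score? And what is the best that any design can do?

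Optimal design theory chooses inclusion probabilities to minimize an asymptotic variance. Tao, Zeng and Lin (2020) solve this problem for small effects, and Zou et al. (2022) treat general effects for a pseudo-likelihood estimator. Chen and Lumley (2022) and Wang, Wang and Miao (2023) treat design-based and model-free estimation. Selecting subjects in pairs has no role in this theory. For randomized experiments, Armstrong (2022) proves that dependent assignment cannot improve the efficiency bound. All such variance calculations presuppose that covariate effects can be estimated well enough, as does root-$n$ theory for the partially linear logistic model (Tan, 2019; Liu, Zhang and Zhou, 2021). Matching is meant for situations in which that cannot be taken for granted.

We answer both questions in a model with a nonparametric covariate effect. There are three contributions.

1. We give an individually matched design that uses only the Phase I data and the budget, and we bound its risk by an explicit function of the number of available matches (Theorem 1).
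2. We prove that no design and estimator do better, for any covariate distribution (Theorem 2).
3. We find the exact minimax rates of risk-matched designs and of probability sampling designs (Theorems 3 and 4). Both can be polynomially slower.

To our knowledge, this is the first proof that individual matching is optimal among all two-phase designs, and the first separation of these designs in rate.

Several ingredients are borrowed. The exponent $4s/(4s+d)$ is familiar from quadratic functionals (Bickel and Ritov, 1988). Projection kernels and correlated random perturbations come from Robins et al. (2008, 2009). Close pairs are used for variance estimation from complete data by Müller, Schick and Wefelmeyer (2003), Shen et al. (2020) and Aronow and Lopatto (2026). Our splitting of the likelihood over clusters of nearby points follows Shen et al. Querying close pairs from an unlabeled pool appears in property testing (Balcan et al., 2012). The new difficulties are that the design is itself optimized, that the disease may be rare, and that the odds ratio must remain exactly constant under an arbitrary covariate distribution.

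Section 2 sets out the model and the classes of designs. Section 3 describes the matched design, Section 4 states the results, and Section 5 compares the designs. Section 6 discusses limitations. Complete proofs follow in the Supplementary Materials.

## 2. Model and Targets of Estimation

The cohort consists of $N$ independent copies of $(Y,Z,X)$. The outcome $Y\in\{0,1\}$ and the covariates $Z\in[0,1)^d$ form the Phase I data. The biomarker $X\in[0,1]^k$ is seen only if it is measured in Phase II. We assume
$$\operatorname{logit}P(Y=1\mid X,Z)=\beta^\top X+g(Z),$$
with $g$ unknown. If $F_y(\cdot\mid z)$ is the law of $X$ given $Y=y$ and $Z=z$, the model says that
$$F_1(dx\mid z)\propto e^{\beta^\top x}F_0(dx\mid z).\tag{1}$$

Fix $s>0$, $L\ge8$ and $B\ge1$, and put $\ell=\lceil s\rceil-1$. Let $\mathcal H$ be the set of functions whose partial derivatives of order at most $\ell$ are bounded by $L$, and whose derivatives of order $\ell$ are Hölder continuous with exponent $s-\ell$ and constant $L$. Take any probability measure $\nu$ on $[0,1)^d$ and any prevalence level $\omega\in(0,1/4]$. The class $\mathcal P=\mathcal P(\nu,\omega)$ is defined by three conditions.

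- **C1.** $Z$ has density $f$ with respect to $\nu$, and the risk is $p(z)=P(Y=1\mid Z=z)=\omega q(z)$. Here $f,q\in\mathcal H$, and $f$, $q$ and $1-p$ are at least $1/L$.
- **C2.** Relation (1) holds for all $z$, with $\beta\in[-B,B]^k$.
- **C3.** For $y=0,1$ and every measurable $t$ with $|t|\le1$, the map $z\mapsto\int t\,dF_y(\cdot\mid z)$ lies in $\mathcal H$. The covariance matrix of $F_0(\cdot\mid z)$ is at least $I/L$.

The measure $\nu$ may be discrete, continuous, mixed or singular. We write $N_1=\omega N$ for the nominal number of cases, and assume $N_1\ge1$ and $4\le n\le N$.

A *design* measures subjects one at a time. Each choice, and the decision to stop, may depend on the Phase I data, on earlier measurements and on independent randomization. The expected number measured must be at most $n$ under every $P\in\mathcal P$. Let $\mathcal D_{\rm all}$ be the class of all designs.

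Let $\pi(y,z)\in[0,1]$ be a nonrandom function. A design has *envelope* $\pi$ if all measured subjects lie in a set $\bar S$, determined by the Phase I data and the randomization, such that
$$P(J\subset\bar S\mid\text{Phase I data})\le\prod_{i\in J}\pi(Y_i,Z_i)\quad\text{for all }J\subset\{1,\dots,N\}.\tag{2}$$
We require (2) only on a Phase I event $\mathcal E_0$ that has probability at least $7/8$ under every $P\in\mathcal P$. Every design has envelope $\pi\equiv1$. The *intensity* of an envelope is the measure
$$v(dz)=N\{\omega\,\pi(1,z)+\pi(0,z)\}\,\nu(dz).$$
Fix $\kappa\ge1$. We consider two subclasses, $\mathcal D_{\rm RM}\subset\mathcal D_{\rm PS}\subset\mathcal D_{\rm all}$.

- **Probability sampling designs**, $\mathcal D_{\rm PS}$, have an envelope with total intensity at most $2\kappa n$. This class contains independent sampling with any inclusion probabilities that meet the budget. It also contains stratified sampling without replacement, with fractions bounded by such an envelope.
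- **Risk-matched designs**, $\mathcal D_{\rm RM}$, have the envelope $\pi(1,\cdot)=1\wedge(\kappa n/N_1)$, $\pi(0,\cdot)=1\wedge(\kappa n/N)$. This class contains sampling within strata of any score, however it was fitted, provided the sampling fractions obey these bounds.

The RMCC design belongs to $\mathcal D_{\rm RM}$ whenever, with probability at least $7/8$, each case stratum has at least $N_1/\kappa$ members and each control stratum at least $N/\kappa$. With a larger $\kappa$, the class also allows a fixed number of waves of independent sampling in which the score is relearned from earlier assays. To see this, let $\bar S$ contain each subject whose uniform sampling variable falls below the bound in some wave.

For a class $\mathcal D$, the *minimax risk* is
$$R(\mathcal D)=\inf_{\text{design in }\mathcal D}\ \inf_{\hat\beta}\ \sup_{P\in\mathcal P}E|\hat\beta-\beta|.$$
The *detection limit* $\Delta(\mathcal D)$ is the infimum of those $\epsilon>0$ for which some design in $\mathcal D$ admits a test that rejects with probability at most $1/4$ whenever $\beta=0$, and at least $3/4$ whenever $|\beta|\ge\epsilon$. Markov's inequality gives $\Delta(\mathcal D)\le8R(\mathcal D)$. The hypothesis $\beta=0$ is also the hypothesis that the biomarker does not improve the ROC curve or the AUC of the true risk (Pepe et al., 2013).

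All rates are expressed through one function. For dyadic $r\in\{1,1/2,1/4,\dots\}$, partition $[0,1)^d$ into half-open cubes of side $r$, called *cells*. For $a,b\ge1$, put
$$\Phi(x,y)=\min(x,y,xy),\qquad m_r(a,b)=\sum_{C}\Phi\{a\nu(C),b\nu(C)\}.$$
Up to constants, $m_r(a,b)$ is the expected number of disjoint same-cell pairs that can be formed from $a$ cases and $b$ controls (Lemma 1). It is nondecreasing in $r$ and at most $a\wedge b$. Define
$$r(a,b)=\min\{r:\ m_r(a,b)\ge r^{-4s}\},\qquad \varepsilon(a,b)=r(a,b)^{2s}.$$
The function $\varepsilon$ is symmetric, nonincreasing in each argument, and at least $(a\wedge b)^{-1/2}$. For Lebesgue measure, $m_r(a,b)=\min(a,b,abr^d)$, so
$$\varepsilon(a,b)\asymp(a\wedge b)^{-1/2}+(ab)^{-\gamma},\qquad\gamma=\frac{2s}{4s+d}.\tag{3}$$

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $(d,k,s,L,B,\kappa)$. In particular they do not depend on $\nu$, $\omega$, $n$ or $N$.

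## 3. An Individually Matched Sampling Design

The design matches at several calipers, so that it need not know the smoothness.

### Step 1: Count the available matches

Split the cohort into two halves by index. In the first half, compute
$$\hat m_r=\sum_C\min(\text{number of cases in }C,\ \text{number of controls in }C).$$

### Step 2: Choose the calipers

For each integer $j\ge0$ with $2^j\le\min(n/4,\hat m_1)$, let $r_j$ be the smallest dyadic $r\ge2^{-N}$ with $\hat m_r\ge2^j$.

### Step 3: Match and measure

For each such $j$, pair the cases and controls of the second half at random within cells of side $r_j$, forming as many disjoint pairs as possible. Draw $2^j$ of these pairs at random, or all of them if there are fewer, and measure both members. Call this batch $j$.

Batches may overlap. At most $2\sum_j2^j\le n$ subjects are measured. The design uses none of $s$, $\nu$ and $\omega$.

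## 4. Estimation and Inference

### 4.1 A matched-pair estimator

Let $\nu_C$ be $\nu$ conditioned on the cell $C$. Let $\{e_l\}$ be an orthonormal basis in $L^2(\nu_C)$ of the polynomials of degree at most $\ell$, and put $K_C(z,z')=\sum_le_l(z)e_l(z')$. Given $m$ same-cell pairs, each with a case $(Z,X)$ and a control $(Z',X')$, define
$$U(b)=\frac1m\sum_{\rm pairs}K_C(Z,Z')\,\psi_b(X,X'),\qquad\psi_b(x,x')=(x-x')\,e^{-b^\top(x-x')/2}.$$
The *pair estimator* is a measurable minimizer of $|U(b)|$ over $[-B,B]^k$. It is zero if there are no pairs.

When $s\le1$, we have $K_C\equiv1$. The estimator then does not involve $\nu$, so it applies to an arbitrary unknown covariate distribution. If $X$ is also binary, the root of $U$ is the logarithm of the classical ratio of discordant pairs.

Let $\hat\beta$ be the pair estimator from the batch $\hat\jmath$ that minimizes $r_j^{2s}+2^{-j/2}$, with $\hat\beta=0$ if there is no batch.

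**Theorem 1.** *For the design of Section 3,*
$$\sup_{P\in\mathcal P}E|\hat\beta-\beta|\lesssim n^{-1/2}+\varepsilon(N_1,N).$$

The bias at caliper $r$ is of order $r^{2s}$ rather than $r^s$, because random pairing within a cell cancels the first-order imbalance. Balancing this bias against sampling error gives a criterion for the caliper: use the finest one that leaves about $r^{-4s}$ pairs.

### 4.2 No design does better

**Theorem 2.** *For every $\nu$ and $\omega$,*
$$R(\mathcal D_{\rm all})\asymp\Delta(\mathcal D_{\rm all})\asymp n^{-1/2}+\varepsilon(N_1,N).$$

The budget enters only through $n^{-1/2}$. The cost of nonparametric confounding is the same as if the whole cohort had been assayed. Sequential selection, unmatched subjects and larger matched sets can improve only the constant.

### 4.3 Risk matching and probability sampling

**Theorem 3.** *For every $\nu$ and $\omega$,*
$$R(\mathcal D_{\rm RM})\asymp\varepsilon(n\wedge N_1,\,n),\qquad\Delta(\mathcal D_{\rm RM})\asymp\varepsilon(N_1,n).$$
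*Both rates are attained by unmatched case-control sampling. The bound $R(\mathcal D_{\rm RM})\gtrsim\varepsilon(n,n)$ holds even if the law of $(Y,Z)$ is known.*

**Theorem 4.** *If $\nu$ is Lebesgue measure, then for every $\omega$,*
$$R(\mathcal D_{\rm PS})\asymp\Delta(\mathcal D_{\rm PS})\asymp\varepsilon(N_1,n).$$

Two mechanisms produce the lower bounds. The first is confounding. Small oscillations shared by the risk and the biomarker imitate an association, and they can be detected only through measured subjects that lie near a case.

The second is non-collapsibility of the odds ratio (Gail, Wieand and Piantadosi, 1984). Oscillations in the biomarker's distribution attenuate a nonzero $\beta$ even when the risk is constant. They leave no trace in Phase I, and they can be detected only through two measured subjects that lie near each other. This is why a better risk model does not help estimation. Individual matching on the true risk does not help either (Remark 1 in Section S3).

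## 5. Comparison of the Designs

For Lebesgue measure, (3) shows that every rate has the form $(n\wedge N_1)^{-1/2}+M^{-\gamma}$. Table 1 gives $M$.

**Table 1.** The quantity $M$ in the minimax rate.

| Class of designs | Testing | Estimation |
|---|---|---|
| All designs (attained by individual matching) | $N_1N$ | $N_1N$ |
| Probability sampling | $nN_1$ | $nN_1$ |
| Risk matching | $nN_1$ | $n(n\wedge N_1)$ |

*Assays needed for full-cohort accuracy.* By Theorem 2, of order $\varepsilon(N_1,N)^{-2}$ assays are necessary and sufficient to reach the rate of the full cohort. Suppose $N\le N_1^{d/(4s)}$. Then this number is of order $(N_1N)^{4s/(4s+d)}$, whereas probability sampling requires $n\gtrsim N$.

*Root-$n$ inference.* Let $n\le N_1$. Root-$n$ estimation is possible for some design exactly when $n\lesssim(N_1N)^{4s/(4s+d)}$. It is possible under probability sampling exactly when $n\lesssim N_1^{4s/d}$. Under risk matching, the latter condition gives root-$n$ testing. Root-$n$ estimation under risk matching requires $s\ge d/4$, however large the cohort is.

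*Rare diseases.* Suppose the budget is proportional to the number of cases. Then risk matching and probability sampling both have $M\asymp N_1^2$, while individual matching has $M=N_1^2/\omega$. The advantage of individual matching grows as the disease becomes rarer, until the floor $N_1^{-1/2}$ is reached.

*An example.* Take eight continuous covariates, Lipschitz nuisance functions, fixed prevalence and $n\asymp N^{2/3}$. The estimation error is of order $n^{-1/2}$ under individual matching, which is also the full-cohort rate. It is of order $n^{-5/12}$ under the best probability sample and $n^{-1/3}$ under risk matching.

## 6. Discussion

When the covariate effect is only known to be smooth, the attainable accuracy is governed by the number of close case-control pairs in the cohort. An individually matched design spends its budget on those pairs. A design that samples at random within risk strata rarely measures both members of one.

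These conclusions concern rates. They are compatible with the gains in variance that Zhang, Mao and Wang (2026) report under a parametric model. The two designs can also be combined. Spending half of the budget on each keeps the rate of Theorem 1, and it retains their weighted estimators of the AUC and positive predictive value of a working model.

Three questions remain open. First, our constants are not optimized and may grow quickly with $d$, so the theorems do not say at what sample sizes the differences become large. Second, the estimator uses $s$, and for $s>1$ it also uses the reference measure $\nu$. Some such knowledge is probably needed, since Aronow and Lopatto (2026) show that an unknown rough covariate density changes the exponent in variance estimation when $s>1$ and $d>4s$. Third, we have found the rate for detecting an improvement in prediction, but not the rates for estimating the AUC or predictive values of the true nonparametric risk.

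## Supplementary Materials

### S1. Two lemmas on matched pairs

**Lemma 1.** *Consider $N'\ge2$ independent and identically distributed subjects. Let $\hat u_C$ and $\hat v_C$ count the eligible cases and eligible controls in cell $C$, with means $u_C$ and $v_C$. Put $\hat m=\sum_C\min(\hat u_C,\hat v_C)$. Then*
$$E\hat m\asymp\sum_C\Phi(u_C,v_C),\qquad P(\hat m\le E\hat m/2)\le\frac8{E\hat m},\qquad E(1\wedge\hat m^{-1/2})\lesssim(E\hat m)^{-1/2}.$$

*Proof.* The minimum of $\hat u_C$ and $\hat v_C$ is at most each of $\hat u_C$, $\hat v_C$ and $\hat u_C\hat v_C$. Since $E\hat u_C\hat v_C\le u_Cv_C$, the upper bound on the mean follows.

For the lower bound, count cases only among the first $\lfloor N'/2\rfloor$ subjects and controls only among the rest. This gives independent binomial counts with means $x\ge u_C/3$ and $y\ge v_C/3$. By the Paley–Zygmund inequality, a binomial count with mean $x$ exceeds $x/2$ with probability at least $x/\{4(1+x)\}$. The counts are integers, so
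$$E\min(\hat u_C,\hat v_C)\ge\max\Big(1,\frac{x\wedge y}2\Big)\frac{xy}{16(1+x)(1+y)}\gtrsim\Phi(u_C,v_C).$$

Deleting one subject lowers $\hat m$ by at most one. It does so only if the subject's group attains the minimum in its cell, and there are at most $2\hat m$ such subjects. The Efron–Stein inequality therefore gives $\operatorname{Var}\hat m\le2E\hat m$. The last two claims follow from Chebyshev's inequality. ∎

**Lemma 2.** *Suppose that $m\ge1$ disjoint case-control pairs, each within a cell of side $r$, are chosen using only outcomes, cell labels and independent randomization. Let $E_*$ denote expectation given these. For $b\in[-B,B]^k$,*
$$E_*U(b)=-A(b)(b-\beta)+O(r^{2s}),\tag{S1}$$
*where $A(b)$ is symmetric with eigenvalues $\gtrsim1$. The pair estimator satisfies $E_*|\hat\beta-\beta|\lesssim r^{2s}+m^{-1/2}$.*

*Proof.* Given the conditioning, the subjects are independent. In cell $C$, the covariate of a case has $\nu_C$-density proportional to $fq$, and that of a control has $\nu_C$-density proportional to $f(1-p)$. Both densities lie in $[L^{-4},L^4]$.

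Each coordinate of $\psi_b(x,x')$ is a difference of two products $t_1(x)t_0(x')$ of bounded functions. For one such product, put
$$a_1(z)=f(z)q(z)\!\int\! t_1\,dF_1(\cdot\mid z),\qquad a_0(z)=f(z)\{1-p(z)\}\!\int\! t_0\,dF_0(\cdot\mid z).$$
By C1, C3 and Taylor's theorem, each function is within $O(r^s)$ of a polynomial of degree at most $\ell$ on $C$. Let $\Pi$ be the projection onto these polynomials in $L^2(\nu_C)$. Then
$$\iint K_C(z,z')a_1(z)a_0(z')\,d\nu_C\,d\nu_C=\langle a_1,a_0\rangle-\langle a_1-\Pi a_1,\,a_0-\Pi a_0\rangle=\langle a_1,a_0\rangle+O(r^{2s}).$$
Hence the mean contribution of a pair is $\int w\,G_b\,d\nu_C+O(r^{2s})$, where $w\asymp1$ is the product of the two densities and
$$G_b(z)=\iint\psi_b(x,x')\,F_1(dx\mid z)\,F_0(dx'\mid z).$$
The function $e^{\beta^\top x}\psi_\beta(x,x')$ is antisymmetric in $(x,x')$, so (1) gives $G_\beta=0$. Also,
$$-\frac{\partial G_b}{\partial b^\top}=\frac12\iint(x-x')(x-x')^\top e^{-b^\top(x-x')/2}\,dF_1\,dF_0\ \succeq\ \frac{e^{-kB/2}}{2L}\,I$$
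by C3. Integrating along the segment from $\beta$ to $b$ proves (S1).

Next, $\iint K_C^2\,d\nu_C\,d\nu_C$ equals the number of basis functions, so $E_*K_C^2\lesssim1$. Expand $\psi_b=\sum_\alpha(b^\alpha/\alpha!)\psi^{(\alpha)}$, where $|\psi^{(\alpha)}|\le\sqrt k$. Bounding the terms separately shows that $\Xi=\sup_b|U(b)-E_*U(b)|$ satisfies
$$E_*\Xi\lesssim m^{-1/2}\sum_\alpha B^{|\alpha|}/\alpha!\lesssim m^{-1/2}.$$
Finally, $|U(\hat\beta)|\le|U(\beta)|\le\Xi+O(r^{2s})$. Applying (S1) at $b=\hat\beta$ gives $|\hat\beta-\beta|\lesssim\Xi+r^{2s}$. ∎

### S2. Proofs of the upper bounds

**Theorem 1.** Write $m_r=m_r(N_1,N)$. By C1 and Lemma 1, the expected number of pairs at caliper $r$ is $\asymp m_r$ in each half of the cohort. Put
$$\bar r=r(N_1,N)\vee2^{-N},\qquad\epsilon=n^{-1/2}+\bar r^{2s}.$$
Then $m_{\bar r}\ge\epsilon^{-2}$. Since $2^{-2sN}\lesssim N^{-1/2}$, we also have $\epsilon\lesssim n^{-1/2}+\varepsilon(N_1,N)$.

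The event $\mathcal E=\{\hat m_{\bar r}>E\hat m_{\bar r}/2\}$ fails with probability $\lesssim\epsilon^2$. The loss is bounded, so it suffices to work on $\mathcal E$. There, let $2^j$ be the largest power of two not exceeding $\min(n/4,\hat m_{\bar r})$. Then $2^j\gtrsim\epsilon^{-2}$ and $r_j\le\bar r$. By the choice of $\hat\jmath$,
$$r_{\hat\jmath}^{2s}+2^{-\hat\jmath/2}\lesssim\epsilon\quad\text{on }\mathcal E.\tag{S2}$$

Given the first half, Lemmas 1 and 2 bound the risk by a constant times
$$r_{\hat\jmath}^{2s}+2^{-\hat\jmath/2}+m_{r_{\hat\jmath}}^{-1/2}.$$
It remains to control the last term. For $t\ge1$, let $\rho$ be the largest dyadic $r$ with $m_r<(t\epsilon)^{-2}$, if there is one. If $\mathcal E$ holds and $m_{r_{\hat\jmath}}^{-1/2}>t\epsilon$, then $\rho$ exists and $r_{\hat\jmath}\le\rho$. By (S2), this forces $\hat m_\rho\ge2^{\hat\jmath}\gtrsim\epsilon^{-2}$. By Markov's inequality, that event has probability $\lesssim\epsilon^2m_\rho\le t^{-2}$. Integrating over $t$ gives $E(m_{r_{\hat\jmath}}^{-1/2};\mathcal E)\lesssim\epsilon$. ∎

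**Theorem 3, estimation.** Put $c_*=1/(2L^2)$. Independently, measure each case with probability $\rho=1\wedge(c_*n/N_1)$ and each control with probability $c_*n/N$. The expected number measured is at most $n$, and the design lies in $\mathcal D_{\rm RM}$. Pair the measured subjects within cells of side $r=r(n\wedge N_1,n)$. By Lemma 1, the expected number of pairs is $\gtrsim r^{-4s}$. Lemmas 1 and 2 then give risk $\lesssim r^{2s}$.

**Theorem 3, testing.** If $n>N_1$, use $\Delta\le8R$. If $n\le N_1$, carry out the same design in two stages. First declare each control eligible with probability $\omega$. Then measure each case and each eligible control with probability $\rho=c_*n/N_1$.

Pair all cases with eligible controls, measured or not, within cells of side $r=r(N_1,n)$. Let $\hat m$ be the number of pairs. Write $\tilde X=X$ for a measured subject and $\tilde X=0$ otherwise, and put
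$$Q=\frac1{\rho\hat m}\sum_{\rm pairs}K_C(Z,Z')(\tilde X-\tilde X').$$
Condition on outcomes, cell labels, eligibility and the pairing. By (S1), $Q$ has mean $E_*U(0)=A(0)\beta+O(r^{2s})$. Its variance is $\lesssim(\rho\hat m)^{-1}$. Moreover,
$$\rho E\hat m\asymp\rho\,m_r(N_1,N_1)=c_*m_r(n,N_1)\ge c_*r^{-4s}.$$
So $\rho\hat m\gtrsim r^{-4s}$, except on an event of probability $\lesssim r^{4s}$.

Reject when $|Q|$ exceeds a large multiple of $r^{2s}$. If $r$ is below a small constant, Chebyshev's inequality makes both error probabilities at most $1/4$ at a separation $\lesssim r^{2s}$. Otherwise the claim follows from $\Delta\lesssim1$. ∎

**Theorem 4.** If $n>N_1$, Theorem 3 suffices. If $n\le N_1$, let $r$ be the largest dyadic number with $r\le(nN_1)^{-1/(4s+d)}$ and $r^d\le c_*/N_1$. Fix a union of $\lfloor c_*n/(N_1r^d)\rfloor$ cells. In this region, measure every case, and measure each control independently with probability $\omega$. The design meets the budget and lies in $\mathcal D_{\rm PS}$. By Lemma 1, the expected number of pairs is
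$$\asymp nN_1r^d\asymp\min\{(nN_1)^{2\gamma},n\}.$$
Since $r^{2s}\le(nN_1)^{-\gamma}$, Lemmas 1 and 2 give risk $\lesssim n^{-1/2}+(nN_1)^{-\gamma}$. ∎

### S3. A lower bound for each design

Call two cells *neighbors* if their integer coordinates differ by at most 2 in every direction. Let $C^*$ be the union of the at most $5^d$ neighbors of $C$, including $C$ itself. For measures $u$ and $v$, put
$$T_r(u,v)=\sum_C\Phi\{u(C^*),v(C^*)\}.$$

**Proposition 1.** *Consider a design with an envelope of intensity $v$, and let $u=N_1\nu$. For every $\lambda>0$ there is a constant $c>0$, depending only on $\lambda$ and $(d,k,s,L,B)$, with the following properties.*

*(a) If $r^{4s}T_r(u,v)\le\lambda$, no test has both error probabilities at most $1/4$ at separation $cr^{2s}$.*

*(b) If $r^{4s}T_r(v,v)\le\lambda$, every estimator has maximum risk at least $cr^{2s}$, even if the law of $(Y,Z)$ is known.*

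*Proof.* Call a subject *selected* if it lies in $\bar S$. We may give the statistician $X_i$ for every selected subject. In each part we construct two priors on $\mathcal P$ whose values of $\beta$ differ by order $r^{2s}$, and we show that the two laws of the data are within total variation distance $1/4$.

Throughout, $f\equiv1$ and $\sigma=\operatorname{expit}$. The last $k-1$ coordinates of the biomarker are independent fair coins, and $X$ and $\beta$ refer to the first coordinate, which is binary. The letter $D$ denotes absolute constants.

*Step 1: A smooth random field with the same law at every point.* For each cell, choose a smooth $\varphi_C$ with values in $[0,1]$ that equals 1 on $C$, vanishes at sup-distance $r/2$ or more from $C$, and satisfies $|\partial^\alpha\varphi_C|\lesssim r^{-|\alpha|}$ for $|\alpha|\le\lceil s\rceil$. Let the $\theta_C$ be independent and uniform on $[0,2\pi]$, and put
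$$W(z)=\cos\Big\{\sum_C\varphi_C(z)\theta_C\Big\}.$$
At each $z\in[0,1)^d$ one coefficient equals 1, so the argument of the cosine is uniform modulo $2\pi$. Thus $W(z)$ has the law of $W_0=\cos\theta$ with $\theta$ uniform. This law is symmetric and has variance $1/2$. The values of $W$ on cells that are not neighbors depend on disjoint sets of angles.

Fix a small $\eta\in(0,1)$ that depends only on $d$. Call a cell *heavy* if $u(C)+v(C)>\eta$, and *light* otherwise. Put
$$\chi=\prod_{C\text{ heavy}}(1-\varphi_C),\qquad V=\chi W,\qquad\delta=\zeta r^s,$$
where $\zeta>0$ is a small constant. Then $V=0$ on heavy cells, and $\chi=1$ outside the sets $C^*$ with $C$ heavy.

At most $3^d$ of the $\varphi_C$ are nonzero at any point, so $|\partial^\alpha V|\lesssim r^{-|\alpha|}$ for $|\alpha|\le\lceil s\rceil$. Hence $\delta V$ and $\sigma(h+\delta V)-\sigma(h)$ have Hölder norm $\lesssim\zeta$ for any constant $h$. For small $\zeta$, all the distributions below therefore lie in $\mathcal P$.

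*Step 2: The priors for (a).* Under both priors, $p=\omega(1+\delta V)$. Thus $P(Y=y\mid z,\theta)$ is a constant multiple of $1+t_y\delta V(z)$, where $t_1=1$ and $t_0=-\omega/(1-\omega)$. Let $V'$ be an independent copy of $V$, and set
$$P(X=1\mid Y=y,z)=\begin{cases}\sigma\{\delta V(z)\}&\text{under prior 0},\\ \sigma\{h_y+\delta V'(z)\}&\text{under prior 1}.\end{cases}$$
The constants $h_y$ are defined by
$$E\,\sigma(h_y+\delta W_0)=E\{(1+t_y\delta W_0)\,\sigma(\delta W_0)\}.\tag{S3}$$
The left side equals $1/2$ at $h_y=0$, and its slope lies in $[1/6,1/4]$ while $|h_y|+\delta\le1$. The right side equals $1/2+t_y\{\delta^2/8+O(\delta^4)\}$. So $h_y$ has the sign of $t_y$, and $|h_y|\asymp|t_y|\delta^2$ with absolute constants. We have $\beta=0$ under prior 0, and $\beta=h_1-h_0\asymp\delta^2$ under prior 1.

*Step 3: Factorization over clusters.* Generate the outcomes as follows. Each subject is independently *active* with probability $2\omega$. An active subject is a case with probability $\{1+\delta V(Z_i)\}/2$, and an inactive subject is a control. Reveal which unselected subjects are active.

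Let $\mathcal G$ consist of this information, the Phase I data and the randomization. It has the same law under both priors. The set $\bar S$ is a function of the Phase I data and the randomization. Hence, given $\mathcal G$, the density of $\theta$ is proportional to
$$\prod_{i\text{ selected or active}}(1+\tau_i\delta V_i),\qquad V_i=V(Z_i).$$
Here $\tau_i=t_{Y_i}$ for a selected subject and $\tau_i=2Y_i-1$ for an active unselected subject. The field $V'$ is independent of $\mathcal G$.

Form a graph on the subjects that are selected or active. Join two of them if they lie in neighboring light cells, and call the connected components *clusters*. Different clusters involve disjoint sets of angles. Given $\mathcal G$, their biomarker values are therefore independent under both priors.

*Step 4: The distance contributed by one cluster.* Let $\Gamma$ be a cluster of size $m$ with selected part $\Gamma_S$, and put $\tau=\sum_{i\in\Gamma}|\tau_i|$. With $E$ denoting prior expectation, define
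$$\Lambda=\frac{\prod_\Gamma(1+\tau_i\delta V_i)}{E\prod_\Gamma(1+\tau_i\delta V_i)},\qquad G(x)=\prod_{\Gamma_S}2\sigma\{(2x_i-1)\delta V_i\}.$$
Define $\tilde G$ like $G$, with $h_{Y_i}+\delta V_i$ in place of $\delta V_i$. Relative to the uniform law on $\{0,1\}^{\Gamma_S}$, the biomarker values have conditional densities $p_0=E(\Lambda G)$ and $p_1=E\tilde G$ under the two priors.

For small $\zeta$, expanding the products gives
$$|\Lambda-1|\le D^m\tau\delta,\qquad|G-1|\le D^m\delta,\qquad|G-\tilde G|\le D^m\tau\delta^2,\qquad\tilde G\ge2^{-m}.$$
Since $E\Lambda=1$,
$$p_0-p_1=E\{(\Lambda-1)(G-1)\}+E(G-\tilde G).$$
The squared Hellinger distance $H_\Gamma^2=\int(\sqrt{p_0}-\sqrt{p_1})^2$ therefore satisfies
$$H_\Gamma^2\le D^m\tau^2\delta^4.$$

The distance is zero if $\Gamma_S$ is empty. By (S3), it is also zero if $\Gamma=\{i\}$ and $\chi(Z_i)=1$. Every other cluster is of one of three types.

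1. It is a single selected subject lying in $C^*$ for some heavy $C$.
2. It has $m\ge2$ and contains both a selected subject and an active subject. Then $\tau\le m$, and some edge joins a selected subject to an active one. Indeed, if some subject is both selected and active, any edge at that subject will do. Otherwise such an edge exists by connectedness.
3. It has $m\ge2$ and consists of selected inactive controls. Then $\tau\le2\omega m$.

*Step 5: Counting clusters.* Fix cells $C_1,\dots,C_m$ and labels $w_1,\dots,w_m\in\{u,v\}$. Count the ordered $m$-tuples of distinct subjects whose $l$th member lies in $C_l$, is active if $w_l=u$, and is selected if $w_l=v$. Then
$$E(\text{count};\mathcal E_0)\le\prod_{l=1}^m2w_l(C_l).\tag{S4}$$
To see this, condition on $\theta$, the Phase I data and the activity indicators, and apply (2). Then use that the subjects are independent given $\theta$ and that $p\le2\omega$.

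A cluster of type 2 has a spanning tree that contains an edge from a selected subject to an active one. Root the tree at the former, and make the latter its first child. There are at most $4^m$ rooted plane trees with $m$ vertices. Each further vertex lies in one of at most $5^d$ light cells that neighbor the cell of its parent. Summing over its cell and label in (S4) contributes a factor of at most $2\cdot5^d\eta$. So the expected number of type 2 clusters of size $m$, on $\mathcal E_0$, is at most
$$4^{m+1}(2\cdot5^d\eta)^{m-2}\,\Sigma,\qquad\Sigma=\sum_{C,C'\text{ light neighbors}}v(C)u(C').$$
Choose $\eta$ so small that this is summable over $m$ against $m^2D^m$. Type 2 clusters then contribute $\lesssim\delta^4\Sigma$ to $E(\sum_\Gamma H_\Gamma^2;\mathcal E_0)$.

For type 3 the same count holds with $v(C')$ in place of $u(C')$, and there is an extra factor $4\omega^2$ from $\tau^2$. Since $\omega v\le2u$, the contribution is again $\lesssim\delta^4\Sigma$.

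For a light cell $C$, the corresponding terms of $\Sigma$ sum to at most
$$\min\{5^d\eta\,v(C),\ \eta\,u(C^*),\ v(C)u(C^*)\}.$$
Hence $\Sigma\le5^dT_r(u,v)$.

For type 1, fix a heavy cell $C$ and sum $\tau_i^2$ over the selected subjects in $C^*$. By (S4), the expected sum on $\mathcal E_0$ is at most $2v(C^*)$. It is also at most $3u(C^*)$, because cases contribute at most $2u(C^*)$ and controls at most $4\omega^2N\nu(C^*)\le u(C^*)$. Since $C$ is heavy, $\max\{u(C^*),v(C^*)\}>\eta/2$, and so
$$\min\{u(C^*),v(C^*)\}\le(2/\eta)\,\Phi\{u(C^*),v(C^*)\}.$$

Adding the three contributions gives
$$E\Big(\sum_\Gamma H_\Gamma^2;\ \mathcal E_0\Big)\lesssim\delta^4T_r(u,v)\le\zeta^4\lambda.$$
Squared Hellinger distance is subadditive over independent components, and total variation distance is at most Hellinger distance. The total variation distance between the two laws of the data is therefore at most $1/8+O(\zeta^2\sqrt\lambda)$, which is at most $1/4$ for small $\zeta$. The two error probabilities of any test then sum to at least $3/4$. This proves (a).

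*Step 6: Proof of (b).* Take $p\equiv\omega$, so that the law of $(Y,Z)$ is fixed. Define heavy cells and $V$ as in Step 1, with $u$ replaced by $v$. Set
$$P(X=1\mid Y=y,z)=\begin{cases}\sigma(y/2)&\text{under prior 0},\\ \sigma\{h_y+\delta V(z)\}&\text{under prior 1},\end{cases}$$
where now $E\,\sigma(h_y+\delta W_0)=\sigma(y/2)$. By symmetry, $h_0=0$. Since $\sigma''(1/2)<0$, we have $h_1-1/2\asymp\delta^2$. So the two values of $\beta$ differ by order $\delta^2$.

Condition on the Phase I data and the randomization, and form clusters from the selected subjects only. The likelihood ratio of a cluster of size $m$ is $E\prod_i(1+\xi_i)$, where $1+\xi_i$ is the ratio for subject $i$ given $\theta$. We have $|\xi_i|\le D\delta$ and $|E\xi_i|\le D\delta^2$, with $E\xi_i=0$ when $\chi(Z_i)=1$. Hence $H_\Gamma^2\le D^m\delta^4$, and $H_\Gamma^2=0$ for a single subject with $\chi(Z_i)=1$.

Apply Step 5 with every label equal to $v$. Single subjects near a heavy cell $C$ number at most $2v(C^*)$ in expectation, and larger clusters are counted as in type 2. This gives
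$$E\Big(\sum_\Gamma H_\Gamma^2;\ \mathcal E_0\Big)\lesssim\delta^4T_r(v,v)\le\zeta^4\lambda.$$
For small $\zeta$, the total variation distance is again at most $1/4$. The maximum risk of any estimator is then at least $3/8$ of the difference between the two values of $\beta$. ∎

**Remark 1.** The envelope was used only through (S4). Suppose that a single-wave design measures at most $n$ subjects, chosen from their outcomes and true risks alone. This includes individual matching on the true risk. In Step 6 the risk is constant, so the selected covariates are independent draws from $\nu$, and (S4) holds with $v=n\nu$. By (S5) below, the maximum risk is $\gtrsim\varepsilon(n,n)$. A nonconstant risk changes little. If $\nu$ is Lebesgue measure, $d\ge2$, and the risk is a given function of the first covariate, the same argument applied to the other covariates gives this bound with $d-1$ in place of $d$.

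### S4. Proofs of the lower bounds in Theorems 2–4

Suppose that $u\lesssim a\nu$ and $v\lesssim b\nu$. We have $\nu(C^*)\le5^d\max\nu(C')$, with the maximum over the neighbors $C'$ of $C$. Each cell has at most $5^d$ neighbors, and $\Phi(tx,ty)\le t^2\Phi(x,y)$ for $t\ge1$. It follows that $T_r(u,v)\lesssim m_r(a,b)$. By the minimality of $r(a,b)$,
$$r^{4s}T_r(u,v)\lesssim1\qquad\text{at }r=r(a,b)/2.\tag{S5}$$

**Theorem 2.** Every design has envelope $\pi\equiv1$, for which $v\le2N\nu$. Proposition 1(a) and (S5) give $\Delta(\mathcal D_{\rm all})\gtrsim\varepsilon(N_1,N)$.

For the other term, take $f\equiv1$ and $p\equiv\omega$. Under the null, let all coordinates of the biomarker be fair coins. Under the alternative, change the first coordinate among cases to have success probability $\sigma(n^{-1/2})$. The Phase I laws agree. Each measurement adds at most $\log\cosh(n^{-1/2}/2)\le1/(8n)$ to the Kullback–Leibler divergence of the null from the alternative. By the chain rule and the budget, the total divergence is at most $1/8$ for any sequential design. Pinsker's inequality bounds the total variation distance by $1/4$, so $\Delta(\mathcal D_{\rm all})\ge n^{-1/2}$. Theorem 1 and $\Delta\le8R$ complete the proof. ∎

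**Theorem 3.** The envelope satisfies $v\le2\kappa n\nu$. Proposition 1(a) and (S5) give $\Delta(\mathcal D_{\rm RM})\gtrsim\varepsilon(N_1,n)$. Proposition 1(b) and (S5) give $R(\mathcal D_{\rm RM})\gtrsim\varepsilon(n,n)$, even when the law of $(Y,Z)$ is known. Since $R\ge\Delta/8$,
$$R(\mathcal D_{\rm RM})\gtrsim\max\{\varepsilon(N_1,n),\varepsilon(n,n)\}=\varepsilon(n\wedge N_1,n).$$
The matching upper bounds were proved in Section S2. ∎

**Theorem 4.** For Lebesgue measure and any envelope with total intensity at most $2\kappa n$,
$$T_r(u,v)\le\sum_Cu(C^*)v(C^*)\lesssim nN_1r^d.$$
Proposition 1(a) with $r\asymp(nN_1)^{-1/(4s+d)}$ gives $\Delta(\mathcal D_{\rm PS})\gtrsim(nN_1)^{-\gamma}$. Theorem 2 gives $\Delta(\mathcal D_{\rm PS})\gtrsim(n\wedge N_1)^{-1/2}$. By (3), these bounds combine to give $\Delta(\mathcal D_{\rm PS})\gtrsim\varepsilon(N_1,n)$. Section S2 and $\Delta\le8R$ complete the proof. ∎
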